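# Homoclinic tangencies and the bifurcation current for complex Hénon maps of arbitrary Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that three sets coincide in every holomorphic family of complex Hénon maps: the bifurcation locus of saddle periodic points, the closure of the set of non-persistent homoclinic tangencies, and the support of $dd^c$ of the Lyapunov exponent of the measure of maximal entropy. No assumption is made on the Jacobian. The density of tangencies, a weak form of the Palis conjecture, was known only for $|\mathrm{Jac}|<d^{-2}$. We also prove the conjecture that the "substantiality" hypothesis in the theory of weak stability is superfluous.

## 1. Introduction

Hubbard and Oberste-Vorth [HO] proved that, for a hyperbolic polynomial $p$ and small $a\neq0$, the map $(x,y)\mapsto(p(x)-ay,x)$ is conjugate on its Julia set to the projective limit of $p$. How far does such a description persist, and what destroys it?

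In one variable, bifurcations are characterized by critical orbits [MSS, Ly] and by the Lyapunov exponent [DeM]. For surface diffeomorphisms, Palis conjectured that the basic mechanism is homoclinic tangency. We prove the corresponding characterizations for all complex Hénon maps.

### Definitions

A *Hénon map* is a finite composition $f$ of maps $(x,y)\mapsto(p_i(x)-a_iy,x)$, with $a_i\ne0$ and $p_i$ monic of degree $d_i\ge2$. Its degree is $d=\prod d_i$ and its Jacobian is $b=\prod a_i$. Every polynomial automorphism of $\mathbb C^2$ of positive entropy is conjugate to one [FM]. In a *holomorphic family* $(f_\lambda)_{\lambda\in\Lambda}$, the $d_i$ are fixed and the coefficients are holomorphic on a complex manifold $\Lambda$.

We write $J^*_\lambda$ for the closure of the set of saddle periodic points ("saddles"), and $\chi(\lambda)$ for the positive Lyapunov exponent of the measure of maximal entropy.

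The family is *weakly stable*, or simply *stable*, on an open set $U$ if no saddle bifurcates there. Precisely, for each $n$ the set
$$\{(\lambda,z)\in U\times\mathbb C^2: z\text{ is a saddle fixed point of }f_\lambda^n\}$$
is closed in $U\times\mathbb C^2$. It is then a finite unramified cover of $U$. Stability is a local property. The *bifurcation locus* $\mathrm{Bif}$ is the complement of the largest open set on which it holds.

A *homoclinic tangency* of a saddle $q$ at $\lambda_0$ is a tangency between a small disc in $W^u(q)$ and a small disc in $W^s(q)$. It is *non-persistent* if, for some parameters arbitrarily close to $\lambda_0$, the continuations of these discs meet only transversally.

### Previous results

- Dujardin and Lyubich [DL] proved that homoclinic tangencies are dense in $\mathrm{Bif}$ when $|b|<d^{-2}$. Dujardin's ICM survey [Du1] records the expectation that this bound is unnecessary. The consequences for the bifurcation locus drawn in [BD, Du2] inherit the bound.
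- They also proved that stability is equivalent to a branched holomorphic motion of $J^*$ for *substantial* families, those which are dissipative or satisfy a non-resonance condition. Families of Jacobian $1$ are not substantial. Cantat and Dujardin [CD, §2.2] state the conjecture that this hypothesis is superfluous.
- Pluriharmonicity of the Lyapunov exponent characterizes stability for rational maps [DeM]. The same holds for the sum of the exponents of endomorphisms of $\mathbb P^k$ [BBD, BJX]. For Hénon maps, stability easily implies that $\chi$ is pluriharmonic. To my knowledge, the converse was not known for general families in any range of Jacobians.

### New results

**Theorem A.** *For any holomorphic family of Hénon maps, the following are equivalent.*

- **(S)** *The family is stable.*
- **(M)** *Locally, $J^*$ moves under a branched holomorphic motion. That is, each parameter has a neighborhood $U$ and an invariant set $\mathcal G$ of holomorphic maps $U\to\mathbb C^2$ with $\{\gamma(\lambda):\gamma\in\mathcal G\}=J^*_\lambda$ for all $\lambda\in U$.*
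- **(T)** *There is no non-persistent homoclinic tangency.*
- **(L)** *The function $\chi$ is pluriharmonic.*

*Consequently, in every family,*
$$\mathrm{Bif}=\overline{\{\lambda: f_\lambda\text{ has a non-persistent homoclinic tangency}\}}=\operatorname{supp}dd^c\chi .$$
*Moreover, if $\lambda_0\in\mathrm{Bif}$, the continuation of any given saddle of $f_{\lambda_0}$ has non-persistent homoclinic tangencies at parameters arbitrarily close to $\lambda_0$.*

The implication (L)⇒(S) comes from a quantitative result. Let $P_n(x)$ be the first coordinate of $f_\lambda^n(x,y)$. It is monic of degree $d^n$ in $x$. The discriminant
$$\Delta_n(\lambda;y,c)=\prod_{P_n(x)=c}P_n'(x)$$
vanishes exactly when $f^n_\lambda(\mathbb C\times\{y\})$ is tangent to $\{c\}\times\mathbb C$. Fix a smooth compactly supported probability measure $\nu$ on $\mathbb C$, and put
$$\Phi_n(\lambda)=d^{-n}\iint\log|\Delta_n(\lambda;y,c)|\,d\nu(y)\,d\nu(c).$$

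**Theorem B.** *The functions $\Phi_n-n\chi$ are bounded independently of $n$, locally uniformly in $\lambda$. In particular, the $\nu\otimes\nu$-averages of the tangency divisors $(nd^n)^{-1}[\Delta_n=0]$ converge to $dd^c\chi$ at rate $1/n$.*

Theorem A combines with [Du2] and [BD] as follows.

**Corollary C.**

1. *Quadratic homoclinic tangencies unfolding with positive speed are dense in $\mathrm{Bif}$, both in every dissipative family and in the full space of Hénon maps with given degrees $d_i$.*
2. *In the full space, every dissipative map in $\mathrm{Bif}$ is a limit of maps with infinitely many sinks.*
3. *In a connected dissipative family without non-persistent homoclinic tangencies, if one map is hyperbolic on $J^*$, then all are, and they are conjugate on $J^*$. In particular, the projective limit model of [HO] holds throughout any such family that contains one of their maps.*

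We do not prove that stability implies hyperbolicity, nor that the motion in (M) is unbranched.

### Method

A homoclinic point can fail to continue holomorphically in two ways. It can collide with another one, which is a tangency. It can also escape to infinity along $W^u$ or $W^s$.

We prevent escape by building *traps*, which are two-dimensional analogues of Yoccoz puzzle pieces. Traps exist when some saddle is close to being irrationally neutral (§5). A reflection argument shows that bifurcations must occur at such parameters (§4). Unlike [DL], we use neither critical points in parabolic basins nor parabolic implosion.

Several ingredients have earlier sources. The equicontinuity arguments of §3 come from [DL], and Proposition 3.2 has a counterpart on $\mathbb P^k$ in [BJX]. The use of the Denjoy–Carleman–Ahlfors theorem follows [EL, DL]. Lemma 5.1 is a form of the Pommerenke–Levin–Yoccoz inequality; see [Hu], and [Jin] for Hénon maps. The area estimate in §6 is of the type used by Briend and Duval [BrD], and related angle estimates appear in [DDK].

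## 2. Preliminaries

We freely replace $f$ by an iterate so that finitely many given saddles are fixed; $d$ then denotes the degree of that iterate. The inverse $f^{-1}$ is linearly conjugate to a Hénon map, locally holomorphically in $\lambda$. So each statement has a mirror version exchanging stable and unstable objects. A "ball" or "disc" of parameters means an open set biholomorphic to one. We normalize $dd^c\log|z|=\delta_0$.

We use the following known facts.

**(F1)** [BS1, BS3, BLS1] The Green functions $G^\pm_\lambda=\lim d^{-n}\log^+\|f_\lambda^{\pm n}\|$ are continuous in $(\lambda,z)$, plurisubharmonic, and pluriharmonic where positive. Their zero sets $K^\pm_\lambda$ consist of the points with bounded forward, respectively backward, orbit. The sets $K_\lambda=K^+_\lambda\cap K^-_\lambda$ are locally uniformly bounded. The measure of maximal entropy $\mu=dd^cG^+\wedge dd^cG^-$ is ergodic, has support $J^*$, and has one positive and one negative exponent.

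**(F2)** [BLS2] There are $(1-o(1))d^n$ saddles of exact period $n$, and they equidistribute to $\mu$. If $\alpha_p$ denotes the unstable multiplier, then $\chi=\lim (nd^n)^{-1}\sum_p\log|\alpha_p|$, summed over these saddles.

**(F3)** [BLS1, §9] All intersections of stable and unstable manifolds of saddles lie in $J^*$. The transverse homoclinic points of any saddle are dense in $J^*$.

**(F4)** [BLS1, §9; DL, §5] Let $p,q$ be saddles. A disc in $W^u(q)$ on which $G^+$ is not harmonic has a transverse intersection with $W^s(p)$.

**(F5)** [BS6, Theorem 0.1 and Corollary 7.4] If $|b|<1$, then for every saddle $q$ the set $W^s(q)\cap K^-$ has a component that is compact in the topology of $W^s(q)\simeq\mathbb C$.

**(F6)** [BLS1, Lemma 6.4] Suppose two holomorphic discs $D,D'$ have an isolated tangency. Then a disc sufficiently $C^1$-close to $D$ and disjoint from $D$ meets $D'$ only transversally near the tangency.

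Let $q$ be a saddle fixed point followed over a ball, with multipliers $|\alpha|>1>|\beta|$. There are injective immersions $\psi^u_\lambda,\psi^s_\lambda:\mathbb C\to\mathbb C^2$ onto $W^u(q)$ and $W^s(q)$, holomorphic in $(\lambda,\zeta)$, with
$$f\circ\psi^u(\zeta)=\psi^u(\alpha\zeta),\qquad f\circ\psi^s(\zeta)=\psi^s(\beta\zeta).$$
We add the name of the saddle as a subscript when needed.

The function $g_q=G^+\circ\psi^u_q$ is continuous, nonnegative, subharmonic, and harmonic where positive. It satisfies $g_q(\alpha\zeta)=d\,g_q(\zeta)$. It is not identically zero, since $\psi^u$ is unbounded. Hence it is not harmonic near $0$, and by (F4), $W^u(q)$ meets the stable manifold of every saddle transversally.

**Lemma 2.1.** *For saddles $p,q$ of one map, the set $\{(u,s):\psi^u_q(u)=\psi^s_p(s)\}$ is discrete.*

*Proof.* Suppose it contains an irreducible closed curve $Y\subset\mathbb C^2$. On $Y$ we have $G^+(\psi_q^u(u))=G^-(\psi_p^s(s))=0$. So $u$ omits a neighborhood of some $a$, and $s$ omits a neighborhood of some $a'$. Then $1/((u-a)(s-a'))$ is holomorphic on $Y$, nonzero, and tends to $0$ at infinity. This contradicts the maximum principle. ∎

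We need the following form of the inclination lemma.

**Lemma 2.2.** *Let $p$ be a saddle fixed point with unstable multiplier $\alpha$. Let $\varphi_\lambda(\xi)$ be a holomorphic family of germs of curves crossing $W^s(p)$ transversally at $\varphi_\lambda(0)=\psi^s_\lambda(s(\lambda))$, with $s$ holomorphic. Then, locally uniformly in $(\lambda,\xi)$ with $\xi\in\mathbb C$,*
$$f_\lambda^n\big(\varphi_\lambda(\alpha_\lambda^{-n}\xi)\big)\longrightarrow\psi^u_\lambda(c(\lambda)\xi),$$
*where $c$ is holomorphic and nowhere zero.*

*Proof.* In the chart $(x,y)\mapsto\psi^u(x)+\psi^s(y)-p$ we have
$$f(x,y)=\big(\alpha x(1+yA(x,y)),\ yB(x,y)\big).$$
On a small bidisc, $A$ is bounded, $|yA|\le\frac12$ and $|B|\le\theta<1$. Replacing $\varphi(\xi)$ by $f^k\varphi(\alpha^{-k}\xi)$, we may assume that $\varphi(\xi)=(c_0\xi+O(\xi^2),\,y_*+O(\xi))$ lies in this bidisc, with $c_0\neq0$.

As long as the orbit $(x_k,y_k)$ of $\varphi(\alpha^{-n}\xi)$ stays in the bidisc,
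$$|y_k|\le C\theta^k,\qquad x_k=\alpha^kx_0\prod_{j<k}\big(1+y_jA(x_j,y_j)\big).$$
The products are uniformly bounded. So for small $\xi$ the orbit stays in the bidisc up to time $n$. For fixed $j$, $(x_j,y_j)\to(0,\beta^jy_*)$ as $n\to\infty$. Dominated convergence gives $(x_n,y_n)\to(c\xi,0)$ with $c\ne0$. Applying fixed iterates of $f$ extends the convergence to all $\xi$. ∎

**Lemma 2.3.** *A family that is stable along every embedded holomorphic disc in $U$ is stable on $U$.*

*Proof.* Suppose a non-saddle $(\lambda_1,z_1)$ is a limit of saddles in $\{f^n_\lambda(z)=z\}$. Fixed points of $f^n_{\lambda_1}$ are isolated [FM]. So over a small coordinate ball centered at $\lambda_1$, this set has an open and closed part $Y$ whose only point over $\lambda_1$ is $z_1$.

Choose a saddle $(\lambda_2,z_2)\in Y$, and consider the linear disc in this ball through $\lambda_1$ and $\lambda_2$. The saddle continues as a saddle over this disc and stays in $Y$. It therefore reaches $z_1$, a contradiction. ∎

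## 3. Stability and bounded graphs

Let $U$ be a ball. Let $\mathcal K(U)$ be the set of holomorphic maps $\gamma:U\to\mathbb C^2$ with $\gamma(\lambda)\in K_\lambda$ for all $\lambda$. It is compact by Montel's theorem, and $f$ acts on it by $(f\gamma)(\lambda)=f_\lambda(\gamma(\lambda))$. The sets
$$Z_\lambda(U)=\{\gamma(\lambda):\gamma\in\mathcal K(U)\}$$
are compact and $f_\lambda$-invariant.

**Lemma 3.1.** *Let $p_0$ be a saddle fixed point of $f_{\lambda_0}$, and let $\gamma\in\mathcal K(U)$ satisfy $\gamma(\lambda_0)\in W^s(p_0)$. Then $f^n\gamma$ converges exponentially fast, on compact subsets of $U$, to a holomorphic family $p(\lambda)$ of fixed points with $p(\lambda_0)=p_0$.*

*Proof.* By equicontinuity, for all large $n$ and all $\lambda$ in a fixed neighborhood of $\lambda_0$, the point $f^n\gamma(\lambda)$ lies in a prescribed small neighborhood of $p_0$. It therefore lies in the local stable manifold of the continuation of $p_0$. Thus $\|f^{n+1}\gamma-f^n\gamma\|\le C\theta^n$ near $\lambda_0$, with $\theta<1$.

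These differences are holomorphic and locally uniformly bounded on $U$. By the two-constants theorem, they are exponentially small on every compact subset of $U$. ∎

**Proposition 3.2.** *The following are equivalent:*

*(a) the family is stable on $U$;*

*(b) $J^*_\lambda\subset Z_\lambda(U)$ for every $\lambda\in U$;*

*(c) $J^*_{\lambda_0}\subset Z_{\lambda_0}(U)$ for some $\lambda_0\in U$.*

*Proof.* Under (a), every saddle lies on a graph of saddles over $U$, which gives (b). Clearly (b) implies (c).

Assume (c). We first show that every saddle $p_0$ of $f_{\lambda_0}$ continues as a saddle over $U$. Assume $p_0$ is fixed. By (F3) there is $\gamma\in\mathcal K(U)$ such that $\gamma(\lambda_0)\neq p_0$ is homoclinic to $p_0$. By Lemma 3.1 and its mirror version, $f^n\gamma\to p$ exponentially fast as $n\to\pm\infty$. The two limits agree because they agree near $\lambda_0$.

Suppose $\gamma(\lambda)\ne p(\lambda)$. If both eigenvalues at $p(\lambda)$ had modulus at least $1$, then for each $\varepsilon>0$ we would have
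$$\|f_\lambda(z)-p(\lambda)\|\ge(1-\varepsilon)\|z-p(\lambda)\|$$
near $p(\lambda)$, in a suitable norm. This contradicts the exponential convergence of the orbit of $\gamma(\lambda)$. So one eigenvalue has modulus less than $1$. By symmetry, the other has modulus greater than $1$.

Thus $p(\lambda)$ is a saddle outside the proper analytic set $\{\gamma=p\}$. The functions $1/\alpha$ and $\beta$ extend holomorphically across this set, and have modulus less than $1$ by the maximum principle. So $p(\lambda)$ is a saddle throughout $U$.

Distinct continuations of saddles never meet, by the implicit function theorem. Hence at any $\lambda_1\in U$ these continuations account for all but $o(d^n)$ of the saddles of period $n$. By (F2) they are dense in $J^*_{\lambda_1}$. So (c) holds at $\lambda_1$ as well, and every saddle at every parameter continues as a saddle over $U$. This is (a). ∎

This proves **(S)⇔(M)**: under (S), take for $\mathcal G$ the closure of the set of graphs of saddles, and conversely (M) gives (b).

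It also proves the conjecture in [CD, §2.2]. The weakest of the six stability conditions listed there says that saddles continue holomorphically as periodic points. It implies (c) on every ball, hence the strongest of the six.

For a saddle $q$ followed over $U$, define the *homoclinic variety*
$$H_q=\{(\lambda,u,s)\in U\times\mathbb C^2:\psi^u_\lambda(u)=\psi^s_\lambda(s)\}.$$
By Lemma 2.1, near each of its points it is a finite branched cover of an open subset of $U$.

**Proposition 3.3.** *If the family is stable on $U$, then $H_q$ is a union of pairwise disjoint holomorphic graphs over $U$, and near each of its points it coincides with one of them. In particular, (S) implies (T).*

*Proof.* By (F3) and Proposition 3.2, any point of $W^u(q)\cap W^s(p)$, at any parameter, lies on some $\gamma\in\mathcal K(U)$. By Lemma 3.1, $f^{-n}\gamma\to q$ and $f^n\gamma\to p$ locally uniformly. These iterates thus eventually lie in the local invariant manifolds. Therefore
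$$\gamma(\lambda)=\psi^u_{q,\lambda}(u(\lambda))=\psi^s_{p,\lambda}(s(\lambda))$$
with $u,s$ holomorphic on $U$. Taking $p=q$ shows that $H_q$ is a union of graphs.

Suppose two of them satisfy $u_1(\lambda_0)=u_2(\lambda_0)$. Choose two further saddles $q',q''$. By the mirror version of Lemma 2.2, $W^s(q')$ contains discs converging to any given disc of $W^s(q)$. Isolated intersections persist under perturbation. So the first paragraph gives holomorphic functions $a_j$ and $a$ on $U$ with
$$\psi^u_\lambda(a_j(\lambda))\in W^s(q'),\qquad a_j(\lambda_0)\to u_1(\lambda_0),\qquad \psi^u_\lambda(a(\lambda))\in W^s(q'').$$
Distinct stable manifolds are disjoint. Hence, for $i=1,2$, the functions $(a_j-u_i)/(a-u_i)$ omit $0,1,\infty$. They tend to $0$ at $\lambda_0$, so they tend to $0$ everywhere by the theorems of Montel and Hurwitz. Thus $u_1=\lim a_j=u_2$, and the graphs coincide.

Finally, each local irreducible component of $H_q$ at a point is contained in one of the graphs, as one sees by considering a generic point of the component. By disjointness there is only one component. So a multiple intersection remains a single point for nearby parameters, with the same multiplicity, and every tangency persists. ∎

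## 4. Bifurcations accumulate on the saddle side of a neutral arc

In this section $\vartheta\in\mathbb R$, $0<r\le1$, and
$$\Omega=\{\tau\in\mathbb C:|\tau|<r,\ \operatorname{Re}\tau>0\},\qquad L(\tau)=i\vartheta+\tau .$$
Write $\tau=\delta+it$, and let $Q=\{|\delta|<r/4,\ |t|<r/2\}$.

**Lemma 4.1.** *Let $w$ be holomorphic on $\Omega$, with $w(\tau)\notin2\pi i\mathbb Z+L(\tau)\mathbb Z$ for all $\tau$. Then $w$ extends holomorphically to $Q$, with $w(-\bar\tau)=-\overline{w(\tau)}$. For an absolute constant $C$,*
$$\sup_Q|\operatorname{Re}w|\le C+\max_{|t|\le r/2}|\operatorname{Re}w(r/4+it)| .$$

*Proof.* We use Landau's inequality [He]: if $F$ is holomorphic and omits $0$ and $1$ on the disc of center $\tau$ and radius $\delta$, then
$$\left|\frac{F'(\tau)}{F(\tau)}\right|\le\frac C\delta\big(1+\big|\log|F(\tau)|\big|\big).$$

Put $v=\operatorname{Re}w$. Fix $\tau=\delta+it$ with $0<\delta\le r/4$ and $|t|\le r/2$. Let $n$ be an integer nearest to $v(\tau)/\delta$. The function $F=e^{w-nL}$ omits $0$ and $1$, and $\big|\log|F(\tau)|\big|\le\delta/2$. So $|w'(\tau)-n|\le C/\delta$, which gives
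$$\left|\frac{\partial}{\partial\delta}\Big(\frac v\delta\Big)\right|=\frac1\delta\left|\operatorname{Re}w'-\frac v\delta\right|\le\frac{C'}{\delta^2}.$$
Integrating from $\delta$ to $r/4$ gives the stated bound on the right half of $Q$.

By Fatou's theorem, $v$ has a nontangential limit $a$ at almost every point $it_0\in Q$. Suppose $a\ne0$, and let $\epsilon$ be its sign. On the half-plane $\operatorname{Re}\sigma>0$, the functions $w(it_0+\sigma/n)-w(it_0+1/n)$ vanish at $\sigma=1$ and their real parts tend to $0$ locally uniformly. So they tend to $0$. Hence
$$(w-\epsilon nL)(it_0+\sigma/n)=a-\epsilon\sigma+ic_n+o(1),\qquad c_n\in\mathbb R .$$
Along a subsequence, $c_n\to c$ modulo $2\pi$. The function $a+ic-\epsilon\sigma$ has a zero with $\operatorname{Re}\sigma=|a|>0$. By Hurwitz's theorem, $w-\epsilon nL$ takes a value in $2\pi i\mathbb Z$ for some $n$, a contradiction.

So the bounded harmonic function $v$ has boundary value $0$ almost everywhere on $Q\cap i\mathbb R$. It therefore extends continuously by $0$ there, and Schwarz reflection applies. ∎

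**Proposition 4.2.** *A family over $\Omega$ having a saddle fixed point with unstable multiplier $\alpha(\tau)=e^{L(\tau)}$ is not stable.*

*Proof.* Suppose it is stable. Fix $\tau_0\in\Omega$ and a transverse homoclinic point of the saddle, other than the saddle itself. By Proposition 3.3, its unstable coordinate continues to a nowhere vanishing holomorphic function $u$ on $\Omega$.

By Lemma 2.2, $f^j\psi^u(u+\alpha^{-j}\xi)\to\psi^u(c\xi)$ for $\tau$ near $\tau_0$. The limit curve crosses the stable manifold transversally at $\xi=u/c$. So for large $j$ there are homoclinic points with unstable coordinates
$$u_j=u+\alpha^{-j}\xi_j,\qquad \xi_j\to u/c\quad\text{uniformly near }\tau_0, \tag{1}$$
with $\xi_j$ holomorphic.

By Proposition 3.3, the $u_j$ extend to $\Omega$. For large $j$, $u_j(\tau_0)$ differs from $0$ and from all $\alpha^nu(\tau_0)$, $n\in\mathbb Z$. Since homoclinic graphs are disjoint, $u_j/u\notin\{0\}\cup\alpha^{\mathbb Z}$ throughout $\Omega$. By Montel's theorem and (1), $u_j/u\to1$ locally uniformly on $\Omega$.

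Let $w_j=\log(u_j/u)$, with the branch that tends to $0$. Lemma 4.1 applies to $w_j$. The extensions to $Q$ have uniformly bounded real parts and converge on the right half of $Q$. So they are locally uniformly bounded on $Q$.

The functions $h_j=j^{-1}\log|w_j|$ are harmonic and locally uniformly bounded above on $\Omega$. By (1) they converge to $-\operatorname{Re}\tau$ near $\tau_0$, hence on all of $\Omega$ by Harnack's theorem. On $Q$ they are subharmonic, locally uniformly bounded above, and symmetric about the imaginary axis. Thus $h_j\to-|\operatorname{Re}\tau|$ off that axis.

Apply the sub-mean inequality on the circle of radius $r/8$ centered at a small $\varepsilon>0$. Fatou's lemma gives
$$-\varepsilon\le-\frac1{2\pi}\int_0^{2\pi}\Big|\varepsilon+\frac r8\cos\phi\Big|\,d\phi .$$
This is false for small $\varepsilon$. ∎

## 5. Traps and homoclinic tangencies

In this section the parameter space is one-dimensional.

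### 5.1. A Yoccoz inequality

**Lemma 5.1.** *Let $g\not\equiv0$ be continuous, nonnegative and subharmonic on $\mathbb C$, and harmonic where positive. Suppose $g(\alpha\zeta)=d\,g(\zeta)$, with $|\alpha|>1$.*

*(a) The set $\{g>0\}$ has at most $\max(1,\,2\log d/\log|\alpha|)$ components.*

*(b) Let $O$ be a simply connected component, of exact period $m$ under multiplication by $\alpha$. Then there is an injective path $\rho:\mathbb R\to O$ with $\rho(t+m)=\alpha^{-m}\rho(t)$, and*
$$\operatorname{dist}(m\log\alpha,\,2\pi i\mathbb Z)^2\le2m\log d\,\log|\alpha| . \tag{2}$$

*Proof.* The function $g$ has order $\kappa=\log d/\log|\alpha|$. The Denjoy–Carleman–Ahlfors theorem [Ha, Ch. 8] says that, for a subharmonic function of order $\kappa$, each set $\{g>s\}$ has at most $\max(1,2\kappa)$ components. This gives (a).

For (b), note that $g$ is unbounded on each component of $\{g>s\}$, since bounded subharmonic functions on $\mathbb C$ are constant. So for $s>0$, the inclusion $\{g>ds\}\subset\{g>s\}$ is surjective on components. It is bijective on components, because $\{g>ds\}=\alpha\{g>s\}$ has the same finite number of them. Letting $s$ decrease to $0$, we see that $O\cap\{g>s\}$ is connected for every $s>0$.

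Let $\phi:\mathbb D\to O$ be a Riemann map. It has finite radial limits almost everywhere, and these lie in $\partial O\subset\{g=0\}$. So $g\circ\phi$ is the Poisson integral of a singular positive measure $\eta$. Its radial limit is $+\infty$ at $\eta$-almost every point.

If $\eta$ were not a point mass, two radii along which $g\circ\phi\to\infty$ could be separated by two radii along which it is bounded. Then $O\cap\{g>s\}$ would be disconnected for large $s$. So $\eta$ is a point mass. Hence there is a conformal coordinate $w:O\to\{\operatorname{Re}w>0\}$ with $g=\operatorname{Re}w$.

After an imaginary translation of $w$, multiplication by $\alpha^m$ reads $w\mapsto d^mw$. Define $\rho(t)$ by $w=d^{-t}$.

The annulus $O/\alpha^m$ embeds in the torus $\mathbb C^*/\alpha$. The rays $\arg w=\mathrm{const}$ project to a family of closed curves of extremal length $m\log d/\pi$. In the metric $|d\zeta/\zeta|$, each has length at least $\operatorname{dist}(m\log\alpha,2\pi i\mathbb Z)$, and the torus has area $2\pi\log|\alpha|$. This gives (2). ∎

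### 5.2. Construction of traps

**Definition.** An *unstable trap* for a saddle $q$ at $\lambda_1$ is a continuous family of loops $\Gamma_\lambda$ in $\mathbb C$, defined for $\lambda$ near $\lambda_1$, such that:

1. $\psi^u_{q,\lambda}(\Gamma_\lambda)$ is disjoint from $W^s(q)$ for every $\lambda$;
2. $\Gamma_{\lambda_1}$ has nonzero winding number about a point near which $g_{q,\lambda_1}$ is not harmonic.

A *stable trap* is an unstable trap for $f^{-1}$.

Suppose $g_{q,\lambda_1}$ is positive on a Jordan curve and not harmonic inside it. By continuity of $G^+$, this curve, held fixed, is a trap. A compact component of a closed subset of $\mathbb C$ is surrounded by a Jordan curve in the complement. So (F5) and the minimum principle give:
$$\text{if }|b(\lambda_1)|<1,\text{ every saddle has a stable trap at }\lambda_1. \tag{3}$$

**Proposition 5.2.** *Let $p\ne q$ be saddle fixed points at $\lambda_1$, and let $k\ge\max(1,2\log d/\log|\alpha_q|)$ be an integer. Suppose that (2) fails for $\alpha=\alpha_p(\lambda_1)$ and every $m=1,\dots,k$. Then $q$ has an unstable trap at $\lambda_1$.*

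*Proof.* Write $\alpha_\lambda=\alpha_p(\lambda)$ and $\alpha=\alpha_{\lambda_1}$. Choose a transverse intersection $\psi^u_{q,\lambda}(h(\lambda))$ of $W^u(q)$ with $W^s(p)$, with $h$ holomorphic near $\lambda_1$. By Lemma 2.2, locally uniformly in $(\lambda,\xi)$,
$$d^n\,g_{q,\lambda}\big(h(\lambda)+\alpha_\lambda^{-n}\xi\big)\longrightarrow g_\lambda(\xi):=g_{p,\lambda}(c(\lambda)\xi). \tag{4}$$
Put $g=g_{\lambda_1}$.

Suppose first that some component of $\{g>0\}$ is not simply connected. Then $g$ is positive on some Jordan curve and vanishes somewhere inside, so it is not harmonic inside. For large $n$, the left side of (4) at $\lambda_1$ is also positive on this curve and not harmonic inside. This gives a trap.

Otherwise, let $O$ be a component of $\{g>0\}$, with period $m$ and path $\rho$ as in Lemma 5.1. By hypothesis, $m>k$.

*Construction of the loops.* For $0\le j<m$ and $\lambda$ near $\lambda_1$, put
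$$\rho_{j,\lambda}(t)=\alpha_\lambda^{-j}(\alpha/\alpha_\lambda)^t\rho(t),\qquad\text{so that}\quad\rho_{j,\lambda}(t+m)=\alpha_\lambda^{-m}\rho_{j,\lambda}(t).$$
For $\lambda$ near $\lambda_1$, the function $g_\lambda$ has a uniform positive lower bound on the arcs $\rho_{j,\lambda}([0,m])$. By (4) there is $N$, independent of $\lambda$, such that the $m$ tails
$$h(\lambda)+\rho_{j,\lambda}([N,\infty))$$
lie in $\{g_{q,\lambda}>0\}$. They converge to $h(\lambda)$ uniformly in $\lambda$.

By Lemma 5.1(a), $\{g_{q,\lambda_1}>0\}$ has at most $k<m$ components. So at $\lambda_1$ two tails, with indices $i\ne j$, lie in the same component. Join their initial points by a path in that component. For nearby $\lambda$, extend this path by two short segments to the new initial points.

The path, the two tails and $h(\lambda)$ form a continuous family of loops
$$\Gamma_\lambda\subset\{g_{q,\lambda}>0\}\cup\{h(\lambda)\}.$$
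Each point of $\psi^u_{q,\lambda}(\Gamma_\lambda)$ either escapes to infinity or lies in $W^s(p)$. So condition 1 holds.

*The winding number.* We now work at $\lambda_1$ and drop it from the notation. The arcs $\rho_i(\mathbb R)$ and $\rho_j(\mathbb R)$ lie in the distinct components $\alpha^{-i}O$ and $\alpha^{-j}O$. Together with $0$ and $\infty$ they form a Jordan curve $\mathcal C$ on the sphere. Its two complementary domains $S_\pm$ are invariant under multiplication by $\alpha^m$.

The function $g$ is not harmonic on $S_+$. Otherwise it would be harmonic, hence positive, on the connected open set $S_+\cup\alpha^{-i}O\cup\alpha^{-j}O$, and the two components would coincide. The same applies to $S_-$. By (4) with $n\in m\mathbb N$, there are points $a_\pm\in S_\pm$, arbitrarily close to $0$, such that $g_q$ is not harmonic near $h+a_\pm$.

The translated loop $\Gamma-h$ coincides with $\mathcal C$ near $0$. With suitable orientations, they differ by a cycle on the sphere that avoids a disc about $0$. Take $a_\pm$ in this disc. The form $d\log\frac{\xi-a_+}{\xi-a_-}$ is exact outside the disc, and its integral over $\mathcal C$ is $\pm2\pi i$. So the winding numbers of $\Gamma$ about $h+a_+$ and $h+a_-$ differ by $1$. One of them is nonzero, which is condition 2. ∎

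### 5.3. Traps and absence of tangencies imply stability

**Lemma 5.3.** *If $q$ has no non-persistent homoclinic tangency over $U$, then $H_q$ is locally a holomorphic graph over $U$.*

*Proof.* This is clear at transverse intersections. Near a tangency at $\lambda_0$, choose coordinates $(x,y)$, holomorphic in $\lambda$, in which the stable disc is $\{y=0\}$. The unstable disc is then $\{y=F(\lambda,x)\}$. By Lemma 2.1, $F(\lambda_0,\cdot)$ has a zero of finite order $e$ at the tangency point $x=0$. Choose small discs $U'\ni\lambda_0$ and $D\ni0$ such that this is its only zero in $\bar D$, and $F\ne0$ on $\bar U'\times\partial D$.

Let $s_1\ne0$ be the stable coordinate of a transverse homoclinic point. The mirror version of Lemma 2.2 gives $\psi^s(\beta^{-j}s_1+\xi)\to\psi^s(c\xi)$. So, shrinking $U'$ if necessary, $W^s(q)$ contains graphs $y=\varepsilon_j(\lambda,x)$ with $\varepsilon_j\to0$ uniformly near $\bar U'\times\bar D$. For large $j$ the function $\varepsilon_j$ has no zero, because $\beta^{-j}s_1\to\infty$ and $\psi^s$ is injective.

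For large $j$, the curve $\{F=\varepsilon_j\}\subset U'\times D$ is a branched cover of $U'$ of degree $e$. By (F6) its fiber over $\lambda_0$ consists of simple points, so the same holds outside a discrete set of parameters. A multiple point would therefore be a non-persistent tangency. Hence the curve is a union of $e$ graphs $x_{j,1},\dots,x_{j,e}$ over $U'$.

Along a subsequence, $x_{j,i}\to x_i$. The graphs $x_i$ cover $\{F=0\}$, and $x_i(\lambda_0)=0$. Since $\varepsilon_j$ has no zero, neither does $x_{j,1}-x_i$. By Hurwitz's theorem, $x_1\equiv x_i$ for all $i$. ∎

**Proposition 5.4.** *Suppose $q$ has both a stable and an unstable trap at $\lambda_1$, and no non-persistent homoclinic tangency near $\lambda_1$. Then the family is stable near $\lambda_1$.*

*Proof.* Let $U$ be a small disc about $\lambda_1$. Let $\mathcal D^u$ be the set of $(\lambda,u)\in U\times\mathbb C$ such that $u$ lies off the loop of the unstable trap and has nonzero winding number. It is open and bounded, and its boundary in $U\times\mathbb C$ is contained in the union of the loops. Define $\mathcal D^s$ likewise. With $\alpha,\beta$ the multipliers of $q$, put
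$$X_n=\big\{(\lambda,u,s):(\lambda,u)\in\mathcal D^u,\ (\lambda,s)\in\mathcal D^s,\ \psi^u_\lambda(\alpha_\lambda^nu)=\psi^s_\lambda(\beta_\lambda^{-n}s)\big\}.$$

The loops carry no homoclinic points of $q$. So $X_n$ is closed in $U\times\mathbb C^2$, and $X_n\to U$ is proper. By Lemma 5.3 it is a local homeomorphism. Hence $X_n$ is a finite union of graphs over $U$. Therefore $\psi^u_{\lambda_1}(\alpha^nu)\in Z_{\lambda_1}(U)$ whenever $(\lambda_1,u,s)\in X_n$.

We now work at $\lambda_1$. By condition 2 and (F4), the slice of $\mathcal D^u$ contains a point $u_0$ at which $\psi^u$ crosses $W^s(q)$ transversally. Similarly, the slice of $\mathcal D^s$ contains a point $s_0$ at which $\psi^s$ crosses $W^u(q)$ transversally. By Lemma 2.2,
$$\psi^u\big(\alpha^n(u_0+\alpha^{-n}\xi)\big)\to\psi^u(c\xi),\qquad\psi^s\big(\beta^{-n}(s_0+\beta^n\xi)\big)\to\psi^s(c'\xi).$$
So every transverse homoclinic point of $q$ is a limit of points $\psi^u(\alpha^nu_n)$ with $(\lambda_1,u_n,s_n)\in X_n$. By (F3), $J^*_{\lambda_1}\subset Z_{\lambda_1}(U)$. Proposition 3.2 concludes the proof. ∎

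### 5.4. Bifurcations force tangencies

**Theorem 5.5.** *Suppose $q$ continues as a saddle over a disc $U$ and has no non-persistent homoclinic tangency there. Then the family is stable on $U$.*

*Proof.* Suppose not. After passing to an iterate that fixes $q$, some non-saddle point of the curve $\{f_\lambda(z)=z\}$ is a limit of saddles along a local branch. Parametrize this branch as $t\mapsto(\lambda(t),p(t))$ over a small disc, with the non-saddle at $t=0$. After substituting $t^2$ for $t$, the eigenvalues $\alpha(t),\beta(t)$ are holomorphic. Label them so that
$$S=\{t:|\alpha(t)|>1>|\beta(t)|\}$$
is nonempty. Neither eigenvalue is a constant of modulus $1$.

The boundary of $S$ lies in the real-analytic curve $\{|\alpha|=1\}\cup\{|\beta|=1\}$. It is not contained in a closed discrete set, since otherwise the maximum principle would make $S$ the whole disc. So there is a smooth arc $I$, with $S$ on at least one side, along which one of $|\alpha|,|\beta|$ is identically $1$ and the other is either identically $1$ or never $1$. Replacing $f$ by $f^{-1}$ if necessary, assume $|\alpha|=1$ on $I$.

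Choose $t_*\in I$ such that $\lambda'(t_*)\ne0$, $\alpha'(t_*)\ne0$, and neither eigenvalue at $t_*$ is a root of unity. Only countably many points are excluded. Near $\lambda(t_*)$ there is then a parameter coordinate $\tau$ in which $\alpha=e^{i\vartheta+\tau}$. On a small half-disc $\Omega=\{|\tau|<r,\ \operatorname{Re}\tau>0\}$ the point $p$ is a saddle. It is distinct from $q$ there, since $q$ is a saddle at $\tau=0$ and $p$ is not.

We claim that, for small $r$, the saddle $q$ has both traps at every point of $\Omega$.

Fix an integer $k\ge\max(1,2\log d/\log|\alpha_q|)$ valid near $\tau=0$. For $m\le k$, the right side of (2) tends to $0$ as $\tau\to0$. The left side has a positive limit, since $e^{i\vartheta}$ is not a root of unity. So Proposition 5.2 gives unstable traps.

If $|\beta(t_*)|=1$, the same argument for $f^{-1}$ gives stable traps. If $|\beta(t_*)|<1$, then $|b|=|\alpha\beta|<1$ near $t_*$, and (3) gives stable traps. This proves the claim.

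By Proposition 5.4, the family is stable on $\Omega$. This contradicts Proposition 4.2. ∎

## 6. The Lyapunov exponent

### 6.1. Proof of Theorem B

All constants below are uniform for $\lambda$ in a fixed compact set. Choose $R$ large, with $\operatorname{supp}\nu\subset\{|c|<R\}$, and put
$$V=\{|x|,|y|\le R\},\qquad V^+=\{|x|>R,\ |x|\ge|y|\},\qquad V^-=\{|y|>R,\ |y|\ge|x|\}.$$
We have the standard filtration properties [FM, BS1]:
$$f^{\pm1}(V^\pm)\subset V^\pm,\qquad f^{\pm1}(V\cup V^\pm)\subset V\cup V^\pm .$$
Also $|x\circ f|$ is comparable to $|x|^d$ on $V^+$, and $|y\circ f^{-1}|$ is comparable to $|y|^d$ on $V^-$. Let $M\ge2$ bound $|b|$, and $\|Df^{\pm1}\|$ on $V$.

Consider the following random orbit segment $z_k=(x_k,y_k)=f^k(z_0)$, $0\le k\le n$. Choose $y_0$ and $c$ independently with law $\nu$. Then choose $x_0$ uniformly among the $d^n$ roots of $P_n(x_0)=c$. Write $\mathbb P_n$ and $\mathbb E_n$ for probability and expectation. Then
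$$\Phi_n=\mathbb E_n\log|P_n'(x_0)| .$$
Since $|y_0|,|x_n|<R$, the whole segment lies in $V$.

The segment is uniformly distributed among those with prescribed $y_0$ and $x_n$. So the construction is symmetric under reversing time and exchanging $x$ and $y$. Steps 1–3 below have mirror versions with the same proofs.

With $e_1,e_2$ the standard basis, put
$$\mathbf u_k=Df^k(z_0)e_1,\qquad\mathbf v_k=Df^{k-n}(z_n)e_2 .$$
Let $\sigma_k=|\det(\mathbf u_k,\mathbf v_k)|/(\|\mathbf u_k\|\|\mathbf v_k\|)$ be the sine of the angle between these vectors. Since $P_n'=\det(\mathbf u_n,e_2)$,
$$|P_n'|=|b|^{n-k}\,\|\mathbf u_k\|\,\|\mathbf v_k\|\,\sigma_k. \tag{5}$$

**Step 1: an area estimate.** For $0\le k\le n$,
$$\mathbb E_n\frac{\|\mathbf u_k\|^2}{|P_n'|^2}\le Cd^{k-n}. \tag{6}$$

Indeed, given $y_0$, the law of $x_0$ is $\nu_n=d^{-n}P_n^*\nu$. Its density is at most $Cd^{-n}|P_n'|^2$, and it is supported in $\{|P_n|<R\}$. So the conditional expectation is at most $Cd^{-n}$ times the area of $f^k(\mathbb C\times\{y_0\})\cap V$. Both coordinates of $f^k(\cdot,y_0)$ have degree at most $d^k$, so this area is at most $2\pi R^2d^k$.

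**Step 2: changing the length of the segment.** Let $m\le n$ and $|y_0|<R$. Let $F:\mathbb C\to\mathbb C^l$ be a nowhere vanishing polynomial map of degree at most $N$. Then
$$\left|\int\log\|F\|\,d(\nu_n-\nu_m)\right|\le CNd^{-m}. \tag{7}$$

To see this, let $\ell$ be the logarithmic potential of $\nu$, so that $\ell-\log^+|\cdot|$ is bounded. On $V\cup V^+$ we have $|d^{-1}\ell(x\circ f)-\ell(x)|\le C$. Summing along orbits gives
$$|d^{-n}\ell\circ P_n-d^{-m}\ell\circ P_m|\le Cd^{-m}\quad\text{on }\mathbb C .$$
The logarithmic potential of $\nu_n-\nu_m$ differs from this function by a constant and vanishes at infinity. So it is $O(d^{-m})$.

Up to a constant, $\log\|F\|$ is the logarithmic potential of a positive measure of mass at most $N$. Fubini's theorem now gives (7).

**Step 3: expansion with exponentially high probability.** There is $\theta<1$ such that, for $0\le k\le k+j\le n$,
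$$\mathbb E_n\log\Big(1+\frac{\|\mathbf u_k\|^2}{\|\mathbf u_{k+j}\|^2}\Big)\le C\theta^j. \tag{8}$$

Call the integrand $W$. Fix $\varepsilon>0$ with $M^{2\varepsilon}\le d^{1/2}$. Put $i=\lfloor\varepsilon j\rfloor$ and $m=\min(n,k+j+i)$. For segments of length $m$ we have $|P_m'|\le\|\mathbf u_m\|\le M^i\|\mathbf u_{k+j}\|$. So by (6),
$$\mathbb E_mW\le CM^{2i}d^{k-m}\le Cd^{-j/2}.$$
If $m=n$ we are done. Otherwise, write
$$W=2\log\|(\mathbf u_k,\mathbf u_{k+j})\|-2\log\|\mathbf u_{k+j}\| .$$
Both vectors are nowhere vanishing polynomials in $x_0$ of degree at most $d^{k+j}$. By (7), $|\mathbb E_nW-\mathbb E_mW|\le Cd^{-i}$. This proves (8).

**Step 4: the angle.** For $0\le k\le n$,
$$\mathbb E_n|\log\sigma_k|\le C. \tag{9}$$

Let $0\le l<l+j\le n$. By (8), its mirror version and Markov's inequality, outside an event of probability $C\theta^j$ we have
$$\|\mathbf u_{l+j}\|>2\|\mathbf u_l\|\quad\text{and}\quad\|\mathbf v_{l+j}\|<\tfrac12\|\mathbf v_l\| .$$
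Write $\mathbf u_l/\|\mathbf u_l\|=a\,\mathbf v_l/\|\mathbf v_l\|+e$, with $|a|\le1$ and $\|e\|=\sigma_l$. Applying $Df^j$ gives $2<\frac12+M^j\sigma_l$, so $\sigma_l>M^{-j}$. Exchanging the two vectors and applying $Df^{-j}$ gives $\sigma_{l+j}>M^{-j}$.

Put $T=\log_M(1/\sigma_k)$. If $j\le n/2$, we may take $l=k$ or $l=k-j$. Thus $\mathbb P_n(T>j)\le C\theta^j$ for $j\le n/2$. For $t\le4n$, the choice $j=\lfloor t/8\rfloor$ gives $\mathbb P_n(T>t)\le C\theta^{t/8}$.

By (5) and (6), $\mathbb E_n\sigma_k^{-2}\le CM^{4n}$. So for $t\ge4n$ we have $\mathbb P_n(T>t)\le CM^{4n-2t}\le CM^{-t}$. Integrating these two tail bounds proves (9).

**Step 5: almost additivity.** Define, using segments of length $m$,
$$A_m=\mathbb E_m\log\|\mathbf u_m\|,\qquad B_m=m\log|b|+\mathbb E_m\log\|\mathbf v_0\| .$$
Take logarithms and expectations in (5). By (9), and by (7) and its mirror version,
$$\Phi_n=A_k+B_{n-k}+O(1)\qquad(0\le k\le n).$$
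Since $A_0=B_0=0$, both $A_m$ and $B_m$ equal $\Phi_m+O(1)$. Hence $|\Phi_{k+m}-\Phi_k-\Phi_m|\le C$. Applying Fekete's lemma to $\Phi_n+C$ and to $C-\Phi_n$ gives a number $\chi'$ with
$$|\Phi_n-n\chi'|\le C .$$

**Step 6: $\chi'=\chi$.** The law of $z_k$ under $\mathbb P_n$ is
$$dd^c\big(d^{-k}\ell(y\circ f^{-k})\big)\wedge dd^c\big(d^{k-n}\ell(x\circ f^{n-k})\big).$$
The two potentials converge locally uniformly to $G^-$ and $G^+$. Therefore
$$\text{the law of }z_k\text{ under }\mathbb P_n\text{ tends to }\mu\text{ as }k\to\infty\text{ and }n-k\to\infty. \tag{10}$$

Average the laws of $(z_k,[\mathbf u_k])\in V\times\mathbb P^1$ over $0\le k<n$, and let $\tilde\mu$ be a weak limit of these averages. It is invariant under the projectivized derivative, and it projects to $\mu$ by (10). Since $A_n/n\to\chi'$,
$$\chi'=\int\log\frac{\|Df(z)\mathbf u\|}{\|\mathbf u\|}\,d\tilde\mu .$$
By (8),
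$$\int\log\Big(1+\frac{\|\mathbf u\|^2}{\|Df^j(z)\mathbf u\|^2}\Big)d\tilde\mu\le C\theta^j .$$
By Fatou's lemma, $\tilde\mu$-almost no direction is the Oseledets stable direction. So $j^{-1}\log(\|Df^j\mathbf u\|/\|\mathbf u\|)\to\chi$ almost everywhere. Invariance and dominated convergence give $\chi'=\chi$.

This proves the first assertion of Theorem B. The second follows by applying $dd^c$ and the Poincaré–Lelong formula. ∎

### 6.2. Harmonicity implies stability

**Proposition 6.1.** *A family over a disc on which $\chi$ is harmonic is stable.*

*Proof.* Fix a relatively compact disc $D(\lambda_0,r_0)$ of parameters. By Theorem B, the subharmonic functions $\Phi_n-n\chi$ are bounded in absolute value on its closure by a constant $C$. By Jensen's formula, the mass of $dd^c\Phi_n$ on $U=D(\lambda_0,r)$ is at most $2C/\log(r_0/r)$. Choose $r$ so that this is at most $\frac14$.

Let $N_n(y,c)$ be the number of zeros of $\Delta_n(\cdot\,;y,c)$ in $U$, with multiplicity. Then
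$$\iint N_n\,d\nu\,d\nu\le d^n/4 .$$

For almost every $(y,c)$, the roots of $P_n(x)=c$ are simple at $\lambda_0$. The monodromy of the roots around a zero of order $e$ of the discriminant is a product of at most $e$ transpositions. So at least $d^n-2N_n$ roots are fixed by the whole monodromy group. These roots extend holomorphically over $U$.

Thus, with $\mathbb P_n$-probability at least $\frac12$, the random segment at $\lambda_0$ extends to a holomorphic family of orbit segments over $U$, with $y_0$ and $x_n$ constant. All these segments lie in $V$.

Let $Y_m$ be the set of values $\gamma(\lambda_0)$ of holomorphic maps $\gamma:U\to\mathbb C^2$ such that $f^j_\lambda\gamma(\lambda)\in V$ for all $\lambda\in U$ and $|j|\le m$. By Montel's theorem the sets $Y_m$ are compact, and they decrease to $Z_{\lambda_0}(U)$. We have shown that
$$\mathbb P_{2n}(z_n\in Y_m)\ge\tfrac12\qquad(n\ge m).$$
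By (10), $\mu_{\lambda_0}(Y_m)\ge\frac12$ for every $m$. Hence $\mu_{\lambda_0}(Z_{\lambda_0}(U))\ge\frac12$.

The set $Z_{\lambda_0}(U)$ is invariant, so it has full measure by ergodicity. It is closed, so it contains $J^*_{\lambda_0}$. By Proposition 3.2, the family is stable on $U$. ∎

## 7. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Section 3 gives (S)⇔(M) and (S)⇒(T).

Let $\lambda_0\in\mathrm{Bif}$, let $q$ be a saddle of $f_{\lambda_0}$, and let $U$ be a small ball about $\lambda_0$ over which $q$ persists. By Lemma 2.3, the family is not stable along some disc in $U$. By Theorem 5.5, $q$ has a tangency that is non-persistent along this disc, hence non-persistent in $\Lambda$. This proves (T)⇒(S) and the last assertion of the theorem.

Under (S), the functions $(nd^n)^{-1}\sum_p\log|\alpha_p(\lambda)|$ of (F2) are nonnegative and pluriharmonic on every ball. They converge pointwise to $\chi$, so $\chi$ is pluriharmonic by Harnack's theorem. Thus (S)⇒(L). Proposition 6.1 and Lemma 2.3 give (L)⇒(S).

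Applying the equivalences to open subsets of $\Lambda$ gives the two descriptions of $\mathrm{Bif}$. ∎

*Proof of Corollary C.* In a dissipative family, or in the full space, every non-persistent homoclinic tangency is a limit of quadratic tangencies unfolding with positive speed [Du2, Theorem A.1, Corollary A.2 and the paragraph following it]. Together with Theorem A, this gives (1).

In the full space, every dissipative map with a homoclinic tangency is a limit of maps with infinitely many sinks [Du2, Theorem B.2]. This gives (2).

In (3), the family is stable by Theorem A. By the main theorems of [BD], in a connected stable dissipative family, hyperbolicity on $J^*$ propagates from one parameter to all, with a topological conjugacy on $J^*$. ∎
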